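# The L² Hodge theorem and the spectral gap on loop groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected compact Lie group, and give its based loop group the pinned Brownian motion measure. We prove that, in every degree, the unreduced $L^2$-cohomology is isomorphic to the real cohomology and the Hodge–Kodaira operator has a spectral gap. In degree zero this is the Poincaré inequality for pinned Brownian motion on $G$.

## 1. Introduction

Let $G$ be a compact, connected, simply connected Lie group with Lie algebra $\mathfrak g$ and any bi-invariant metric. Let $P$ be the space of continuous paths $\gamma:[0,1]\to G$ with $\gamma_0=e$, and let $\mu$ be the Brownian motion measure on $P$. Put $\pi(\gamma)=\gamma_1$. The fibre $\Omega_a=\pi^{-1}(a)$ carries the pinned Brownian motion measure $\nu_a$. Put
$$\mathsf H=\{h\in H^1([0,1],\mathfrak g):h_0=0\},\qquad |h|^2=\int_0^1|\dot h|^2dt,\qquad \mathsf H_0=\{h\in\mathsf H:h_1=0\}.$$
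As in [A1], we differentiate along the right-invariant fields $X_hF(\gamma)=\frac{d}{ds}\big|_{0}F(e^{sh}\gamma)$.

A $p$-form on $\Omega_a$ is a measurable map into the Hilbert exterior power $\Lambda^p\mathsf H_0$. On $P$ we use $\Lambda^p\mathsf H$. Let $\mathcal C$ be the space of *cylinder forms*, that is, pull-backs of smooth forms under the maps $\gamma\mapsto(\gamma_{t_1},\dots,\gamma_{t_N})$. Let $d$ be the $L^2$-closure of the exterior derivative on $\mathcal C$. The Hodge–Kodaira operator $\square_p$ on $p$-forms is the self-adjoint operator of the form
$$Q(\alpha)=\|d\alpha\|^2+\|d^*\alpha\|^2,\qquad \operatorname{Dom}Q=\operatorname{Dom}d\cap\operatorname{Dom}d^*.$$
By Lemma 1 below, this agrees with the definition in [A1].

### Known results

The $L^2$-cohomology is trivial on Wiener space (Shigekawa [S]) and on $P$ (Fang–Franchi [FF1]). Fang and Franchi [FF2] constructed the complex on $\Omega_e$. To my knowledge, the best results on its cohomology are the following.

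* Gross [G2] proved that $\ker\square_0=\mathbb R$.
* Aida [A1] proved that $\ker\square_1=0$. He also showed that a closed 1-form in $L^2\cap\mathbb D^{\infty,r}$, $1<r<2$, has a measurable primitive. No integrability of the primitive is obtained.
* Kusuoka [K] announced, for Wiener submanifolds modelling loop spaces, a map from harmonic $p$-forms onto the real cohomology that is injective for $p=0,1$.
* Léandre [L1, L2] identified certain stochastic Sobolev cohomologies of loop spaces with the real cohomology. These are not $L^2$ theories and do not determine $\ker\square_p$.

As for spectral gaps, Gross [G1] proved a logarithmic Sobolev inequality for $\nu_e$ with an added unbounded potential. Driver and Lohrenz [DL] proved one without potential for the heat kernel measure, which is a different measure. For pinned Brownian motion, the Poincaré inequality holds over hyperbolic space [CLW] and fails over some simply connected compact manifolds [E]. Aida [A2] notes that no simply connected compact example with a spectral gap was known. His recent paper [A3] treats Dirichlet eigenvalues on subdomains of $\Omega_a$.

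### New results

Let $m_1,\dots,m_\ell\ge1$ be the exponents of $G$. Classically, $H^*(G;\mathbb R)$ is an exterior algebra on generators of degrees $2m_j+1$, and $H^*(\Omega_a;\mathbb R)$ is a polynomial algebra on generators of degrees $2m_j$ [PS, §4.11]. In (7.1) we write down right-invariant forms $y_j$ of degree $2m_j$ that are closed on $\Omega_a$.

**Theorem.** *For every $a\in G$ and every $p\ge0$ the following hold on $(\Omega_a,\nu_a)$.*

1. *The monomials of degree $p$ in $y_1,\dots,y_\ell$ form a basis of the unreduced $L^2$-cohomology $\ker d_p/\operatorname{ran}d_{p-1}$.*
2. *$\ker\square_p\cong H^p(\Omega_a;\mathbb R)$. Thus*
$$\sum_{p\ge0}t^p\dim\ker\square_p=\prod_{j=1}^\ell\frac1{1-t^{2m_j}}.$$
3. *There is $\lambda_p>0$ with $\operatorname{spec}\square_p\subset\{0\}\cup[\lambda_p,\infty)$. Moreover*
$$L^2(\Omega_a;\Lambda^p\mathsf H_0)=\ker\square_p\oplus\operatorname{ran}d_{p-1}\oplus\operatorname{ran}d_p^*,$$
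*and both ranges are closed.*

**Corollary.** *For all $f\in\mathbb D^{1,2}(\Omega_a)$,*
$$\operatorname{Var}_{\nu_a}(f)\le\lambda_0^{-1}\int|df|^2\,d\nu_a .$$
*Every closed $L^2$ form $\alpha$ of odd degree $p$ equals $du$ for some $u\in\operatorname{Dom}d$ with $\|u\|\le\lambda_p^{-1/2}\|\alpha\|$. In particular, every closed $L^2$ one-form has a primitive in $\mathbb D^{1,2}$.*

The proof does not give explicit values for the $\lambda_p$.

### Method

We use the fibration $\Omega_a\to P\to G$. Its local trivializations change the measure by unbounded factors $e^{O(\varepsilon\psi)}$, for a function $\psi$ defined below. So they do not preserve $L^2$.

The main new estimate is a Hardy inequality: $\psi$ is form-bounded with relative bound zero (§3). It implies that the heat semigroup on forms gains a weight $e^{c\psi}$, so small weights do not change the cohomology (§§4–5). A Čech argument over a fine cover of $G$ then computes the unreduced cohomology (§§6–7). Since this is finite-dimensional, the spectral gap follows.

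Several tools are borrowed. The path fibration was used in stochastic cohomology by Léandre. We also use the exponential weight method of Agmon and Davies, the averaged homotopy operator of Iwaniec and Lutoborski, and a form of Zeeman's comparison argument.

## 2. Calculus

In this section $(Y,\nu,\mathsf H_Y)$ is either $(P,\mu,\mathsf H)$ or $(\Omega_a,\nu_a,\mathsf H_0)$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\nu)$. Let $q_t(g)$ be the heat kernel from $e$ to $g$.

### 2.1 Standard facts

Let $b_t=\int_0^t\circ d\gamma_s\,\gamma_s^{-1}$. Under $\mu$ this is a Brownian motion in $\mathfrak g$. It is also defined under $\nu_a$, since the bridge is a semimartingale. We regard our measures as laws of the pair $(\gamma,b)$, which we still denote by $\gamma$. Then $\mu=\int_G\nu_a\,q_1(a)\,da$.

For piecewise smooth $h\in\mathsf H$ put $b(h)=\int_0^1(\dot h,db)$. On the time interval $[0,\frac12]$, the measure $\nu_a$ has bounded density with respect to $\mu$. Together with time reversal this gives
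$$\int e^{\lambda\sup_t|b_t|}d\nu<\infty\quad\text{for all }\lambda,\qquad \|b(h)\|\le C|h|. \tag{2.1}$$

An $H^1$ path $k$ in $G$ with $k_0=e$ acts by $\gamma\mapsto k\gamma$ and
$$b_t(k\gamma)=\int_0^t\dot kk^{-1}ds+\operatorname{Ad}(k_t)b_t-\int_0^t\Big(\frac d{ds}\operatorname{Ad}k_s\Big)b_s\,ds. \tag{2.2}$$
For piecewise smooth $k$ and $F\ge0$, the quasi-invariance formula [MM, G1] reads
$$q_1(k_1a)\int F\,d\nu_{k_1a}=q_1(a)\int F(k\gamma)\exp\Big(-\int_0^1(k^{-1}\dot k,db)-\frac12\int_0^1|\dot k|^2dt\Big)d\nu_a. \tag{2.3}$$

### 2.2 Smooth forms

For a finite set $\mathcal P\subset(0,1]$ containing $1$, let
$$Z=((b_t)_{t\in\mathcal P},b)\in\mathfrak g^{\mathcal P}\oplus L^2([0,1],\mathfrak g).$$
Call a Hilbert-space-valued function on $Y$ *smooth* if it equals $F((\gamma_t)_{t\in\mathcal P},Z)$ for some $\mathcal P$, where $F$ is $C^\infty$ and each derivative of $F$ grows at most polynomially in $Z$. By (2.2),
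$$X_hb_t=h_t+\int_0^t[h,db]=h_t+[h_t,b_t]-\int_0^t[\dot h,b]\,ds. \tag{2.4}$$
Hence $h\mapsto X_hZ$ is a Hilbert–Schmidt operator that depends continuously and affinely on $Z$. So the gradient $XF$ of a smooth function is smooth.

We have $[X_h,X_k]=X_{[k,h]}$. Differentiating (2.3) shows that on smooth functions
$$X_h^*=-X_h+b(h)\qquad(h\in\mathsf H_Y\text{ piecewise smooth}). \tag{2.5}$$

Let $(e_i)$ be an orthonormal basis of $\mathsf H_Y$. Write $X_i=X_{e_i}$, and let $\iota_i$ be contraction with $e_i$. We have
$$\sum_i|e_i(t)|^2\le\dim G,\qquad \sum_i|\iota_i\omega|^2=p|\omega|^2\quad(\omega\in\Lambda^p\mathsf H_Y). \tag{2.6}$$
The exterior derivative of a smooth form is
$$d=\partial+d_{\rm alg},\qquad \partial\alpha=\sum_ie_i\wedge X_i\alpha .$$
Here $d_{\rm alg}$ is the antiderivation given in degree one by $d_{\rm alg}\omega(h,k)=\omega([h,k])$. Bessel's inequality and (2.6) give $\sum_{i,j}\omega([e_i,e_j])^2\le C|\omega|^2$. So $d_{\rm alg}$ is bounded on each $\Lambda^p\mathsf H_Y$.

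On each orbit of the Hilbert Lie group of $H^1$ paths (or loops), $d$ is the ordinary exterior derivative. The usual rules of calculus therefore hold for smooth forms.

A cylinder form $\varphi$ based on $\mathcal P$ takes values in $\Lambda\mathsf H_{\mathcal P}$, where $\mathsf H_{\mathcal P}\subset\mathsf H_Y$ consists of the piecewise linear paths with nodes in $\mathcal P$. The gradients of its coefficients also lie in $\mathsf H_{\mathcal P}$. Summing over an orthonormal basis of this finite-dimensional space, put
$$\partial^*\varphi=\sum_iX_i^*\iota_i\varphi,\qquad \delta\varphi=\partial^*\varphi+d_{\rm alg}^*\varphi .$$
Then $\langle d\alpha,\varphi\rangle=\langle\alpha,\delta\varphi\rangle$ for all smooth $\alpha$.

### 2.3 Approximation

**Lemma 1.** *(i) Suppose $\alpha,\alpha'\in L^2$ and $\langle\alpha,\delta\varphi\rangle=\langle\alpha',\varphi\rangle$ for all $\varphi\in\mathcal C$. Then $\alpha\in\operatorname{Dom}d$ and $d\alpha=\alpha'$.*

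*(ii) $\mathcal C$ is a core for $Q$.*

*Proof.* Since $d_{\rm alg}$ is bounded, we may work with $\partial$ and $\partial^*$. In (i), $\partial\alpha\in L^2$ in the weak sense. In (ii) we take $\alpha\in\operatorname{Dom}Q$, so also $\partial^*\alpha\in L^2$ in the weak sense. By weak compactness and Mazur's theorem, it suffices to find $\varphi_N\in\mathcal C$ converging to $\alpha$ in $L^2$ with $\|\partial\varphi_N\|$ bounded, and in case (ii) with $\|\partial^*\varphi_N\|$ bounded too.

Let $N$ be a power of $2$, $T=1/N$, and $\mathcal P=\{T,2T,\dots,1\}$. The vector $(\gamma_t)_{t\in\mathcal P}$ ranges over a compact manifold $Y_N$, on which its law has a smooth positive density. Let $E_N$ be conditional expectation given this vector. Let $\Pi_N$ be the projection onto $\Lambda\mathsf H_{\mathcal P}$. Then $\alpha_N=\Pi_NE_N\alpha$ is an $L^2$ form on $Y_N$, and $\alpha_N\to\alpha$.

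Conditionally, the $N$ pieces of $\gamma$ are right translates of independent bridges of duration $T$ from $e$ to $g_j=\gamma_{jT}\gamma_{(j-1)T}^{-1}$. For such a bridge ending at $g$, formula (2.3) on $[0,T]$ with $k_t=e^{-t\xi}$ gives
$$\mathbb E\,e^{(\xi,b_T)}=e^{T|\xi|^2/2}\,q_T(e^{-T\xi}g)/q_T(g).$$
Therefore
$$\operatorname{Var}\big((\xi,b_T)\big)=T|\xi|^2+T^2\operatorname{Hess}\log q_T(g)(\xi g,\xi g). \tag{2.7}$$
By Malliavin–Stroock [MS], $T\operatorname{Hess}\log q_T$ converges as $T\to0$, uniformly on compact sets disjoint from the cut locus of $e$. Fix a small closed ball $B$ about $e$. If all $g_j\in B$, it follows that the conditional variance of $b(h)$ is at most $C|h|^2$ for $h\in\mathsf H_{\mathcal P}$, with $C$ independent of $N$.

Choose a smooth conjugation-invariant $\vartheta:G\to[0,1]$, supported in $B$ and equal to $1$ near $e$. Put $\chi_N=\prod_j\vartheta(g_j)$. Then $\chi_N\to1$ pointwise, and
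$$|X_h\chi_N|\le C\sum_j|h_{jT}-h_{(j-1)T}|\le C|h|.$$

Let $\partial_N^*$ be the formal adjoint of $\partial$ on $Y_N$. For smooth $\varphi$ on $Y_N$ we have $\partial_N^*\varphi=E_N\partial^*\varphi$, so
$$\partial^*\varphi=\partial_N^*\varphi+R_N\varphi,\qquad R_N\varphi=\sum_i\big(b(e_i)-E_Nb(e_i)\big)\iota_i\varphi .$$
By (2.7), each $R_N$ is bounded from $L^2$ forms on $Y_N$ to $L^2$ forms on $Y$. By the variance bound and (2.6), the operators $R_N\chi_N$ are bounded uniformly in $N$. Testing against smooth forms on $Y_N$ gives, in the sense of distributions,
$$\partial(\chi_N\alpha_N)=\chi_N\Pi_NE_N\partial\alpha-(R_N\chi_N)^*\alpha+X\chi_N\wedge\alpha_N .$$
In case (ii) it also gives
$$\partial_N^*(\chi_N\alpha_N)=\chi_N\Pi_NE_N\partial^*\alpha-\iota_{X\chi_N}\alpha_N .$$
These expressions and $R_N(\chi_N\alpha_N)$ are bounded in $L^2$ uniformly in $N$.

Friedrichs' mollifier lemma on the compact manifold $Y_N$ now gives a smooth $\varphi_N$ such that $\varphi_N-\chi_N\alpha_N$ and its images under $\partial$, $R_N$ and, in case (ii), $\partial_N^*$ all have norm at most $1/N$. These $\varphi_N$ have the required properties. ∎

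By (2.1), $\operatorname{Dom}Q$ contains $f\omega$ for every cylinder function $f$ and every constant $\omega\in\Lambda^p\mathsf H_Y$. So admitting such forms as cylindrical gives the same operator $\square_p$.

**Lemma 2** ([S], [FF1]). *The unreduced $L^2$-cohomology of $P$ is $\mathbb R$ in degree $0$ and vanishes in positive degrees.*

*Proof.* On Wiener space, Shigekawa's formula says that $d_Wd_W^*+d_W^*d_W$ on $p$-forms is the number operator plus $p$. This gives the assertion there.

The Itô map $\mathcal I$ of $d\gamma=\gamma\circ dw$ is an isomorphism of measure spaces. Its right-trivialized derivative is the orthogonal operator $h\mapsto\int_0^\cdot\operatorname{Ad}(\gamma_s)\dot h_s\,ds$. So $\mathcal I^*$ is unitary on $L^2$ forms.

A cylinder form $\varphi$ is a finite sum of terms $f_0\,df_1\wedge\dots\wedge df_p$. Hence $\mathcal I^*\varphi$ is Malliavin smooth and $d_W\mathcal I^*\varphi=\mathcal I^*d\varphi$. Pairing with cylinder forms gives $d_W^*\mathcal I^*\varphi=\mathcal I^*\delta\varphi$. The first identity shows $\mathcal I^*d\subset d_W\mathcal I^*$. The second, with Lemma 1(i), gives equality. ∎

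### 2.4 Weighted complexes

Put
$$\beta_t=b_t-tb_1,\qquad r=\Big(\int_0^1|\beta_t|^2dt\Big)^{1/2},\qquad \psi=(1+|b_1|^2+r^2)^{1/2}.$$
The function $\psi$ is smooth, and (2.4) gives $|Xb_1|+|X\psi|\le C\psi$. Choose $\zeta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[0,1]$, and put $\zeta_R=\zeta(\psi/R)$. As $R\to\infty$, we have $\zeta_R\to1$ and $X\zeta_R\to0$, pointwise and boundedly.

For open $U\subset G$ put $P_U=\pi^{-1}(U)$. Smooth forms on $P_U$ are defined as before, with bounds locally uniform in $\gamma_1\in U$. The *basic sets* in $P_U$ are the sets $\{\gamma_1\in K,\ \psi\le R\}$ with $K\subset U$ compact. The basic sets in $\Omega_a$ are the sets $\{\psi\le R\}$. Let $L^2_{\rm loc}$ be the Fréchet space of forms that are square integrable on every basic set.

The operator $d$ on smooth forms is closable in $L^2_{\rm loc}$. To see this, integrate by parts against $f(\gamma_1)\zeta_R\varphi$ with $f\in C_c^\infty(U)$ and $\varphi\in\mathcal C$, omitting $f$ on $\Omega_a$.

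Let $W$ be $P_U$ or $\Omega_a$. Let $m$ be a measure on $W$ whose density with respect to $\nu$ is bounded above and away from zero on each basic set. Using the closure of $d$ in $L^2_{\rm loc}$, define the complex
$$A(W,m)=\{\alpha:\ \alpha\in L^2(m),\ d\alpha\in L^2(m)\}.$$
Multiplication by a bounded smooth function with bounded gradient preserves $A(W,m)$ and obeys the Leibniz rule. In particular, $\zeta_R\alpha\to\alpha$ in the graph norm.

We have
$$A(Y,\nu)=\operatorname{Dom}d. \tag{2.8}$$
The inclusion $\supset$ is clear. Conversely, for $\alpha\in A(Y,\nu)$ and $\varphi\in\mathcal C$, smooth approximation gives
$$\langle d\alpha,\zeta_R\varphi\rangle=\langle\alpha,\zeta_R\delta\varphi-\iota_{X\zeta_R}\varphi\rangle .$$
Let $R\to\infty$ and apply Lemma 1(i).

It follows that bounded smooth functions with bounded gradient preserve $\operatorname{Dom}d$. By duality they also preserve $\operatorname{Dom}d^*$.

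## 3. A Hardy inequality

In §§3–5 we work on $\Omega_a$. **All constants in these sections are independent of $a$.**

For $h\in\mathsf H_0$, formula (2.4) gives
$$X_hb_1=\Big[\int_0^1h\,dt,\;b_1\Big]-\int_0^1[\dot h,\beta]\,dt .$$
The first term is orthogonal to $b_1$. Also $\|X_h\beta\|_{L^2[0,1]}\le C\psi|h|$. Hence $|X_h\psi^2|\le Cr\psi|h|$, that is,
$$|X\psi|\le Cr. \tag{3.1}$$

For piecewise smooth $h,k\in\mathsf H_0$ define
$$\tau(h,k)=\int_0^1[\dot k,h]\,dt,\qquad \Gamma(h,k)_t=\int_0^t[\dot k,h]\,ds-t\,\tau(h,k).$$
Then $\tau$ is symmetric, $\Gamma(h,k)\in\mathsf H_0$, and $[k,h]=\Gamma(h,k)-\Gamma(k,h)$. By (2.4) and invariance of the metric,
$$X_hb(k)=(h,k)+b(\Gamma(h,k))+(\tau(h,k),b_1). \tag{3.2}$$

**Proposition 3.** *For every smooth real function $f$ and every $\epsilon>0$,*
$$\int r^2f^2d\nu_a\le C(\|Xf\|^2+\|f\|^2), \tag{3.3}$$
$$\int\psi f^2d\nu_a\le\epsilon\|Xf\|^2+C_\epsilon\|f\|^2. \tag{3.4}$$

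*Proof.* Expand $0\le\|2X_hf-b(h)f\|^2$ and integrate the cross term by parts. This gives
$$\int\big(b(h)^2-2X_hb(h)\big)f^2\le4\|X_hf\|^2. \tag{3.5}$$
Fix an orthonormal basis of $\mathfrak g$.

*Proof of (3.3).* Take $h_t=\frac{\sqrt2\sin(\pi jt)}{\pi j}\,v$, where $j\ge1$ and $v$ is a basis vector. These paths are orthonormal in $\mathsf H_0$. Since $[\dot h,h]=0$, we have $X_hb(h)=1$. So
$$\int b(h)^2f^2\le4\|X_hf\|^2+2\|f\|^2 .$$
The numbers $b(h)/(\pi j)$ are the Fourier sine coefficients of $\beta$. Multiplying by $(\pi j)^{-2}$ and summing over $j$ and $v$ gives (3.3).

*Proof of (3.4).* Take distinct basis vectors $u,v$, and put $z=[u,v]$ and
$$h_j(t)=\frac{(1-\cos2\pi jt)\,u+(\sin2\pi jt)\,v}{2\pi j}.$$
The $h_j$ are orthonormal in $\mathsf H_0$, and direct integration gives $\tau(h_j,h_j)=z/(2\pi j)$. For smooth $k\in\mathsf H_0$ we have $b(k)=-\int(\ddot k,\beta)\,dt$. Hence $|b(\Gamma(h_j,h_j))|\le C_jr$.

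Sum (3.5) over $h_1,\dots,h_N$, discard the terms $b(h_j)^2$, and use (3.2). Do the same with $u$ and $v$ interchanged. With $S_N=\sum_{j\le N}(\pi j)^{-1}$, we obtain for both signs
$$\pm S_N\int(z,b_1)f^2\le4\|Xf\|^2+C_N\int(1+r)f^2. \tag{3.6}$$

The smooth function $s=(z,b_1)/\psi$ is bounded and has bounded gradient. Apply (3.6) with sign $+$ to $(1+s)f$ and with sign $-$ to $(1-s)f$, and add. Since $(1+s)^2-(1-s)^2=4s$, we get
$$4S_N\int\frac{(z,b_1)^2}{\psi}f^2\le C\|Xf\|^2+C_N\int(1+r)f^2,$$
with $C$ independent of $N$.

Since $\mathfrak g$ is semisimple, the finitely many vectors $z$ span $\mathfrak g$. Also $\psi\le|b_1|^2/\psi+1+r$. Summing over $z$ therefore gives
$$\int\psi f^2\le\frac{C}{S_N}\|Xf\|^2+C_N\int(1+r)f^2 .$$
The harmonic series diverges, so we can fix $N$ with $C/S_N\le\epsilon/2$. To finish, use $r\le\epsilon'r^2+1/\epsilon'$ and (3.3), with $\epsilon'$ sufficiently small. ∎

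## 4. Coercivity on forms

**Proposition 4.** *For every $p$-form $\alpha\in\operatorname{Dom}Q$,*
$$\int\big(\psi+|X\psi|^2\big)|\alpha|^2d\nu_a\le C_p\big(Q(\alpha)+\|\alpha\|^2\big).$$

*Proof.* By Lemma 1(ii) and Fatou's lemma we may assume $\alpha\in\mathcal C$. We use a Weitzenböck computation; compare [FF2, A1]. The sums below run over an orthonormal basis of $\mathsf H_{\mathcal P}$ and are finite. Put $\alpha_i=\iota_i\alpha$. Then
$$\|\partial\alpha\|^2=\|X\alpha\|^2-\sum_{i,j}\langle X_i\alpha_j,X_j\alpha_i\rangle,\qquad \|\partial^*\alpha\|^2=\sum_{i,j}\langle X_iX_j^*\alpha_j,\alpha_i\rangle .$$
By (2.5) and (3.2),
$$[X_h,X_k^*]=(h,k)+X^*_{\Gamma(h,k)}+X_{\Gamma(k,h)}+(\tau(h,k),b_1).$$
Consequently
$$\begin{aligned}\|\partial\alpha\|^2+\|\partial^*\alpha\|^2={}&\|X\alpha\|^2+p\|\alpha\|^2+2\sum_{i,j}\langle\alpha_j,X_{\Gamma(e_i,e_j)}\alpha_i\rangle\\&+\sum_{i,j}\big\langle(\tau(e_i,e_j),b_1)\alpha_j,\alpha_i\big\rangle .\end{aligned} \tag{4.1}$$

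For $u\in\mathsf H_{\mathcal P}$, (2.6) gives $\sum_i|\Gamma(e_i,u)|^2\le C|u|^2$, and clearly $|\tau(u,u)|\le C|u|^2$. Fix an element of an orthonormal basis of $\Lambda^{p-1}\mathsf H_{\mathcal P}$, and let $u_j$ be the corresponding component of $\alpha_j$. With $u=\sum_ju_je_j$, we have pointwise
$$\Big|\sum_{i,j}u_jX_{\Gamma(e_i,e_j)}u_i\Big|=\Big|\sum_iX_{\Gamma(e_i,u)}u_i\Big|\le C|u|\Big(\sum_i|Xu_i|^2\Big)^{1/2}.$$
Sum over the components. The two sums in (4.1) are then bounded in absolute value by $Cp\|\alpha\|\|X\alpha\|$ and $Cp\int|b_1||\alpha|^2$ respectively. Since $d_{\rm alg}$ is bounded, it follows that
$$\|X\alpha\|^2\le C_p\Big(Q(\alpha)+\int\psi|\alpha|^2\Big).$$

Apply (3.4) to the components of $\alpha$, with $\epsilon=1/(2C_p)$. This gives $\|X\alpha\|^2\le C_p'(Q(\alpha)+\|\alpha\|^2)$. The proposition now follows from (3.1), (3.3) and (3.4). ∎

## 5. Small weights do not change the cohomology

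Put $\|\alpha\|_c=\|e^{c\psi}\alpha\|$ and $A_c(a)=A(\Omega_a,e^{2c\psi}\nu_a)$. Call a chain map an *$L$-equivalence* if it induces isomorphisms on cohomology in all degrees $\le L$.

**Proposition 5.** *For every $L$ there is $c_0\in(0,1]$, independent of $a$, such that the inclusion $A_c(a)\subset A_{c'}(a)$ is an $L$-equivalence whenever $-c_0\le c'\le c\le c_0$.*

*Proof.* By Proposition 4 we can choose $c_0$ so that, in degrees $\le L+1$,
$$\int\big(2c_0\psi+c_0^2|X\psi|^2\big)|v|^2\le\tfrac12\big(Q(v)+\|v\|^2\big). \tag{5.1}$$

The function $\psi_R=\psi/(1+\psi/R)$ is smooth and bounded, with bounded gradient. It increases to $\psi$ as $R\to\infty$, and $|X\psi_R|\le|X\psi|$. Let $\lambda:[0,1]\to[-c_0,c_0]$ be affine, so that $|\lambda'|\le2c_0$. For $\alpha\in L^2$ put
$$g_t=\lambda(t)\psi_R,\qquad u_t=e^{-t\square}\alpha,\qquad v_t=e^{g_t}u_t .$$
The Leibniz rule and the identity $|h\wedge v|^2+|\iota_hv|^2=|h|^2|v|^2$ give
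$$Q(u_t,e^{2g_t}u_t)=Q(v_t)-\int|Xg_t|^2|v_t|^2 .$$
So for $t>0$, by (5.1),
$$\frac d{dt}\|v_t\|^2=2\lambda'\!\int\psi_R|v_t|^2-2Q(v_t)+2\int|Xg_t|^2|v_t|^2\le\|v_t\|^2-Q(v_t).$$
Hence
$$\sup_{t\le1}\|v_t\|^2+\int_0^1Q(v_t)\,dt\le C\|v_0\|^2 .$$
Also $e^{g_t}d^*u_t=d^*v_t+\iota_{Xg_t}v_t$, so $\|e^{g_t}d^*u_t\|^2\le C(Q(v_t)+\|v_t\|^2)$.

Define
$$\mathcal T=e^{-\square},\qquad \mathcal S=\int_0^1d^*e^{-t\square}\,dt .$$
Letting $R\to\infty$, we obtain for all $c,c'\in[-c_0,c_0]$
$$\|\mathcal T\alpha\|_c\le C\|\alpha\|_{c'},\qquad \|\mathcal S\alpha\|_c\le C\|\alpha\|_c. \tag{5.2}$$
For the first bound take $\lambda(0)=c'$ and $\lambda(1)=c$. For the second take $\lambda\equiv c$. By density, $\mathcal T$ and $\mathcal S$ extend consistently to all these weighted spaces.

As in any Hilbert complex, for $\alpha\in\operatorname{Dom}d$ we have
$$d\mathcal T\alpha=\mathcal Td\alpha,\qquad \alpha-\mathcal T\alpha=d\mathcal S\alpha+\mathcal Sd\alpha. \tag{5.3}$$
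Now let $\alpha\in A_c(a)$ have degree $\le L$, with $|c|\le c_0$. By (2.8), the identities (5.3) apply to $\zeta_R\alpha$. Letting $R\to\infty$, and using (5.2) and the closedness of $d$, we get (5.3) for $\alpha$.

Thus $\mathcal T:A_{c'}(a)\to A_c(a)$ induces an inverse to the inclusion on cohomology in degrees $\le L$. ∎

## 6. Local structure of the path fibration

Let $\varepsilon>0$ be small. For $\xi\in\mathfrak g$ with $|\xi|<\varepsilon$ and $\gamma\in\Omega_a$, put
$$\Phi_a(\xi,\gamma)_t=e^{t\xi}\gamma_t .$$
This is a bijection onto $P_{B(a,\varepsilon)}$. Its right-trivialized differential is
$$\mathfrak g\oplus\mathsf H_0\ni(\xi',h)\longmapsto\big(\partial_{\xi'}e^{t\xi}\big)e^{-t\xi}+\operatorname{Ad}(e^{t\xi})h_t\in\mathsf H .$$
This operator is independent of $\gamma$, smooth in $\xi$, and unitary at $\xi=0$. So it and its inverse are uniformly bounded.

By (2.2), $\Phi_a$ and its inverse preserve smooth forms, and
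$$|\psi(\Phi_a(\xi,\gamma))-\psi(\gamma)|\le C|\xi|\,\psi(\gamma). \tag{6.1}$$
Let $J$ be the Jacobian of $\exp$. By (2.3),
$$\Phi_a^*\mu=q_1(a)J(\xi)\,e^{-(\xi,b_1)-|\xi|^2/2}\,d\xi\,d\nu_a. \tag{6.2}$$
Thus $\Phi_a$ identifies $L^2_{\rm loc}$, and the closure of $d$ in it, with the corresponding objects for the product measure $d\xi\,d\nu_a$.

For $|c|\le1$ let $m_{a,c}$ be the image of $e^{2c\psi(\gamma)}d\xi\,d\nu_a(\gamma)$ under $\Phi_a$. This is a finite measure by (2.1). By (6.1) and (6.2),
$$\Big|\log\frac{dm_{a,c}}{d\mu}-2c\psi\Big|\le\kappa\psi+C,\qquad \kappa:=C_1\varepsilon, \tag{6.3}$$
where $C_1$ is independent of $a$, $c$ and $\varepsilon$.

For open $U\subset B(a,\varepsilon)$ write $A(U;a,c)=A(P_U,m_{a,c})$. If also $U\subset B(a',\varepsilon)$, then (6.3) gives
$$\begin{aligned}A(U;a,c)&\subset A(U;a',c')&&\text{if }c'\le c-\kappa,\\ A(U;a,c)&\subset A(P_U,\mu)\subset A(U;a,c')&&\text{if }c\ge\kappa,\ c'\le-\kappa .\end{aligned} \tag{6.4}$$

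Call $U\subset B(a,\varepsilon)$ *$a$-convex* if $U=\exp(V)a$ for a nonempty convex open set $V\subset\{|\xi|<\varepsilon\}$. Let $\operatorname{pr}:P_U\cong V\times\Omega_a\to\Omega_a$ be the projection.

**Lemma 6.** *If $U$ is $a$-convex, then $\operatorname{pr}^*:A_c(a)\to A(U;a,c)$ induces isomorphisms on cohomology.*

*Proof.* We work on $V\times\Omega_a$. For $\xi_0\in V$ let $i_{\xi_0}(\gamma)=(\xi_0,\gamma)$. Linear contraction of $V$ to $\xi_0$ gives the usual homotopy operator on smooth forms:
$$\alpha-\operatorname{pr}^*i_{\xi_0}^*\alpha=d\mathcal K_{\xi_0}\alpha+\mathcal K_{\xi_0}d\alpha, \tag{6.5}$$
$$|\mathcal K_{\xi_0}\alpha|(\xi,\gamma)\le C\int_0^1|\alpha|(s\xi+(1-s)\xi_0,\gamma)\,ds .$$
Let $\mathcal K$ and $\mathcal J$ be the averages of $\mathcal K_{\xi_0}$ and $i_{\xi_0}^*$ over $\xi_0$ in a closed ball $V_0\subset V$. Both preserve smooth forms.

For convex $V'$ with $V_0\subset V'\subset V$, and for $F\ge0$,
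$$\int_{V_0}\int_{V'}F(s\xi+(1-s)\xi_0)\,d\xi\,d\xi_0\le2^{\dim G}|V|\int_{V'}F .$$
To see this, change variables in $\xi$ if $s\ge\frac12$, and in $\xi_0$ otherwise. Hence $\mathcal K$ is continuous on $L^2_{\rm loc}$ and bounded on $L^2(m_{a,c})$. The operators $\mathcal J$ and $\operatorname{pr}^*$ are likewise continuous between the corresponding spaces.

By approximation, $\mathcal J$ and $\operatorname{pr}^*$ are chain maps between the weighted complexes, with $\mathcal J\operatorname{pr}^*=1$ and $1-\operatorname{pr}^*\mathcal J=d\mathcal K+\mathcal Kd$. ∎

**Lemma 7.** *Let $L$ and $c_0$ be as in Proposition 5, and let $U'\subset U$ both be $a$-convex.*

*(i) If $-c_0\le c'\le c\le c_0$, the restriction $A(U;a,c)\to A(U';a,c')$ is an $L$-equivalence.*

*(ii) If $U'$ is also $a'$-convex and $-c_0+3\kappa\le c\le c_0$, the restriction $A(U;a,c)\to A(U';a',c-\kappa)$ is an $L$-equivalence.*

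*Proof.* Restriction commutes with $\operatorname{pr}^*$. So (i) follows from Lemma 6 and Proposition 5.

By (i), in proving (ii) we may assume $U=U'$. Consider the inclusions
$$A(U;a,c)\to A(U;a',c-\kappa)\to A(U;a,c-2\kappa)\to A(U;a',c-3\kappa).$$
By (i), both composites of two consecutive maps are $L$-equivalences. So the middle map is both surjective and injective on cohomology in degrees $\le L$. Hence the first map is an $L$-equivalence too. ∎

## 7. Proof of the Theorem

### 7.1 The forms $y_j$

Let $I_1,\dots,I_\ell$ be homogeneous generators of the invariant polynomials on $\mathfrak g$, of degrees $m_j+1$. We view them as symmetric multilinear forms. Let $\theta=dg\,g^{-1}$, so that $d\theta=\frac12[\theta,\theta]$. By the classical theorem of Hopf, Chevalley and Cartan [GHV, Ch. VI], the forms
$$x_j=I_j(\theta,d\theta,\dots,d\theta)$$
are closed, and $H^*(G;\mathbb R)$ is the exterior algebra on their classes.

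On $P$, let $\theta_t$ be the constant $\mathfrak g$-valued form $h\mapsto h_t$, and write $\dot\theta_t(h)=\dot h_t$. Define the transgression forms (compare [PS, §4.11])
$$y_j=-(2m_j+1)\int_0^1I_j(\theta_t,\dot\theta_t,d\theta_t,\dots,d\theta_t)\,dt. \tag{7.1}$$
For a unit vector $v\in\mathfrak g$, the map $\omega\mapsto\int_0^1\omega_t\otimes(\dot\theta_t,v)\,dt$ is an isometry from $L^2([0,1];\Lambda^q\mathsf H)$ into $\Lambda^q\mathsf H\otimes\mathsf H$. The forms $\theta_t$ and $d\theta_t$ are bounded uniformly in $t$. So $y_j$ is a well-defined constant element of $\Lambda^{2m_j}\mathsf H$.

We claim that
$$dy_j=\pi^*x_j. \tag{7.2}$$
By continuity it suffices to check this on smooth elements of $\mathsf H$. Put
$$\omega_1=I_j(\dot\theta_t,d\theta_t,\dots,d\theta_t),\qquad \omega_2=I_j(\theta_t,d\dot\theta_t,d\theta_t,\dots,d\theta_t).$$
We have $[\theta_t,\theta_t]=2d\theta_t$, $[\theta_t,\dot\theta_t]=d\dot\theta_t$ and $[\theta_t,d\theta_t]=0$. Invariance of $I_j$ therefore gives $\omega_2=2\omega_1$. Hence
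$$\frac{\partial}{\partial t}I_j(\theta_t,d\theta_t,\dots,d\theta_t)=\omega_1+m_j\omega_2=(2m_j+1)\omega_1,$$
$$dI_j(\theta_t,\dot\theta_t,d\theta_t,\dots,d\theta_t)=\omega_1-\omega_2=-\omega_1 .$$
Integrating in $t$ proves (7.2). In particular, the restriction of $y_j$ to $\mathsf H_0$ is a closed form on $\Omega_a$.

For open $U\subset G$, let $\mathcal E(U)$ be the algebra of smooth forms $\varphi$ on $U$ with $\varphi$ and $d\varphi$ bounded. Define the differential graded algebra
$$M(U)=\mathcal E(U)\otimes\mathbb R[\eta_1,\dots,\eta_\ell],\qquad\deg\eta_j=2m_j,\quad d\eta_j=x_j .$$
By (7.2), the rules $\varphi\mapsto\pi^*\varphi$ and $\eta_j\mapsto y_j$ define a chain map from $M(U)$ to bounded smooth forms on $P_U$. It commutes with restriction.

Filtering by degree in $\eta$ shows that $M(G)$ has the same cohomology as the Koszul complex $\Lambda[x]\otimes\mathbb R[\eta]$. So its cohomology is $\mathbb R$, in degree $0$.

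### 7.2 The cover

Fix $a\in G$ and $L\ge2$, and take $c_0$ from Proposition 5. Let $\{a_i\}$ be a maximal $\varepsilon$-separated subset of $G$ with $a_0=a$. The balls $U_i=B(a_i,\varepsilon)$ cover $G$. By comparing volumes, the multiplicity of this cover is at most some $n_0$ independent of $\varepsilon$. Choose $\varepsilon$ so small that
$$(n_0+3)\kappa\le c_0/2 .$$

Let $\mathcal N$ be the nerve of the cover, and put $U_\sigma=\bigcap_{i\in\sigma}U_i$ for each simplex $\sigma$. For $g$ near $e$, the function $\xi\mapsto\operatorname{dist}(e^\xi,g)^2$ is convex on a fixed ball about $0$. So, for small $\varepsilon$, the set $U_\sigma$ is $a_i$-convex for every $i\in\sigma$. In particular the cover is good. Hence $\mathcal N$ is homotopy equivalent to $G$, and so it is connected and simply connected.

To each simplex attach four complexes:
$$M_\sigma=M(U_\sigma),\qquad D_\sigma=A(P_{U_\sigma},\mu),\qquad B^\pm_\sigma=A\big(U_\sigma;\,a_{\min\sigma},\,\pm\tfrac{c_0}2-\kappa\dim\sigma\big).$$
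By (6.4), each of these families has restriction maps from a face $\sigma'\subset\sigma$ to $\sigma$. By §7.1 and (6.4), there are chain maps
$$M_\sigma\to B_\sigma^+\to D_\sigma\to B^-_\sigma$$
that commute with restriction. Taking total complexes of the alternating Čech double complexes gives
$$\operatorname{Tot}M\to\operatorname{Tot}B^+\to\operatorname{Tot}D\to\operatorname{Tot}B^- .$$

### 7.3 The total complexes

Take a smooth partition of unity on $G$ with supports contained in the $U_i$. Multiplication by its members, followed by extension by zero, preserves the families $M$ and $D$. The usual Čech–de Rham argument [BT, §8] therefore identifies the cohomology of $\operatorname{Tot}M$ with that of $M(G)$, and the cohomology of $\operatorname{Tot}D$ with that of $A(P,\mu)$. By §7.1, Lemma 2 and (2.8), both are $\mathbb R$ in degree $0$, generated by the constant $1$, and vanish in positive degrees.

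By Lemma 7(i), each map $B^+_\sigma\to B_\sigma^-$ is an $L$-equivalence. Hence $\operatorname{Tot}B^+\to\operatorname{Tot}B^-$ is an $(L-1)$-equivalence. This map factors through $\operatorname{Tot}D$. So $H^q(\operatorname{Tot}B^+)$ injects into $H^q(\operatorname{Tot}D)$ for $q\le L-1$. Since $\operatorname{Tot}B^+$ contains the constant $1$, we conclude that
$$\operatorname{Tot}M\to\operatorname{Tot}B^+\ \text{ is an }(L-1)\text{-equivalence}. \tag{7.3}$$

### 7.4 Passing to the fibre

On a ball $B(a_i,2\varepsilon)$ choose smooth forms $u_j$ with $du_j=x_j$. The elements $\eta_j-u_j$ are closed. If $i\in\sigma$, the Poincaré lemma for $\mathcal E(U_\sigma)$ gives
$$H^*(M_\sigma)=\mathbb R[\eta_1-u_1,\dots,\eta_\ell-u_\ell]. \tag{7.4}$$
So the restriction maps of $M$ induce isomorphisms on cohomology. By Lemma 7(ii), the restriction maps of $B^+$ are $L$-equivalences.

Let $C_\sigma$ be the mapping cone of $M_\sigma\to B_\sigma^+$, with $C^q_\sigma=M_\sigma^{q+1}\oplus(B^+_\sigma)^q$ for $q\ge-1$. By the five lemma, the restriction maps induce isomorphisms on $H^q(C_\sigma)$ for $q\le L-1$. For these $q$, the assignment $\sigma\mapsto H^q(C_\sigma)$ is thus a local system on $\mathcal N$. Since $\mathcal N$ is simply connected, the local system is constant. Call its fibre $F^q$.

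By (7.3), $H^q(\operatorname{Tot}C)=0$ for $q\le L-2$. Suppose that $F^q\neq0$ for some $q\le L-2$, and take the least such $q$. The spectral sequence of the double complex then gives
$$H^q(\operatorname{Tot}C)=H^0(\mathcal N;F^q)=F^q\ne0,$$
a contradiction. Hence every map $M_\sigma\to B^+_\sigma$ is an $(L-2)$-equivalence.

Take $\sigma=\{0\}$, so that $B_\sigma^+=A(B(a,\varepsilon);a,c_0/2)$. Let $p\le L-2$. By (7.4), the monomials
$$\omega=\prod_j(y_j-\pi^*u_j)^{k_j}$$
of degree $p$ form a basis of $H^p(B^+_\sigma)$.

Each $\omega$ is smooth, closed and bounded. Apply (6.5) with $\xi_0=0$. The form $\mathcal K_0\omega$ is smooth and bounded, with bounded differential $\omega-\operatorname{pr}^*i_0^*\omega$. So $\omega$ is cohomologous to $\operatorname{pr}^*i_0^*\omega$ in $B_\sigma^+$. Since $\pi^*u_j$ restricts to zero on the fibre, $i_0^*\omega=\prod_jy_j^{k_j}$.

By Lemma 6, the monomials of degree $p$ in the $y_j$ form a basis of $H^p(A_{c_0/2}(a))$. By Proposition 5 they form a basis of $H^p(A_0(a))$. By (2.8), this space is $\ker d_p/\operatorname{ran}d_{p-1}$. Since $L$ was arbitrary, part 1 of the Theorem follows.

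### 7.5 Closed range and the spectral gap

Give $\operatorname{Dom}d_{p-1}$ the graph norm. Then $d_{p-1}$ is a bounded operator from this Hilbert space to $\ker d_p$. By part 1 its range has finite codimension, so the range is closed. This holds in every degree. By the closed range theorem, the adjoints have closed range as well.

The weak Hodge decomposition therefore becomes
$$L^2=\ker\square_p\oplus\operatorname{ran}d_{p-1}\oplus\operatorname{ran}d_p^*,$$
and $\ker\square_p\cong\ker d_p/\operatorname{ran}d_{p-1}$. With part 1, this proves part 2.

Closed range also gives $\|\alpha\|\le C\|d\alpha\|$ on $\operatorname{Dom}d\cap\operatorname{ran}d_p^*$, and $\|\alpha\|\le C\|d^*\alpha\|$ on $\operatorname{Dom}d^*\cap\operatorname{ran}d_{p-1}$. Hence there is $\lambda_p>0$ such that $Q(\alpha)\ge\lambda_p\|\alpha\|^2$ for all $\alpha\in\operatorname{Dom}Q$ orthogonal to $\ker\square_p$. This proves part 3. ∎

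*Proof of the Corollary.* By part 2, $\ker\square_0$ consists of the constants. So part 3 for $p=0$ is the Poincaré inequality. For odd $p$ we have $\square_p\ge\lambda_p$. If $\alpha$ is closed, then $u=d^*\square_p^{-1}\alpha$ satisfies $du=\alpha$ and $\|u\|^2=\langle\alpha,\square_p^{-1}\alpha\rangle\le\lambda_p^{-1}\|\alpha\|^2$. ∎

## References

[A1] S. Aida, *Vanishing of one dimensional L²-cohomologies of loop groups*, J. Funct. Anal. 261 (2011); arXiv:1108.5564.

[A2] S. Aida, *Asymptotics of spectral gaps on loop spaces over a class of Riemannian manifolds*, arXiv:1401.6739.

[A3] S. Aida, *Asymptotics of lowlying Dirichlet eigenvalues of Witten Laplacians on domains in pinned path groups*, arXiv:2512.09419.

[BT] R. Bott and L. Tu, *Differential Forms in Algebraic Topology*, Springer, 1982.

[CLW] X. Chen, X.-M. Li and B. Wu, *A Poincaré inequality on loop spaces*, J. Funct. Anal. 259 (2010).

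[DL] B. Driver and T. Lohrenz, *Logarithmic Sobolev inequalities for pinned loop groups*, J. Funct. Anal. 140 (1996).

[E] A. Eberle, *Absence of spectral gaps on a class of loop spaces*, J. Math. Pures Appl. 81 (2002).

[FF1] S. Fang and J. Franchi, *A differentiable isomorphism between Wiener space and path group*, Séminaire de Probabilités XXXI (1997).

[FF2] S. Fang and J. Franchi, *De Rham–Hodge–Kodaira operator on loop groups*, J. Funct. Anal. 148 (1997).

[GHV] W. Greub, S. Halperin and R. Vanstone, *Connections, Curvature, and Cohomology*, Vol. III, Academic Press, 1976.

[G1] L. Gross, *Logarithmic Sobolev inequalities on loop groups*, J. Funct. Anal. 102 (1991).

[G2] L. Gross, *Uniqueness of ground states for Schrödinger operators over loop groups*, J. Funct. Anal. 112 (1993).

[K] S. Kusuoka, *De Rham cohomology of Wiener–Riemannian manifolds*, Proc. ICM Kyoto 1990.

[L1] R. Léandre, *Cohomologie de Bismut–Nualart–Pardoux et cohomologie de Hochschild entière*, Séminaire de Probabilités XXX (1996), 68–99.

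[L2] R. Léandre, *Brownian cohomology of an homogeneous manifold*, in New Trends in Stochastic Analysis, World Scientific, 1997, 305–347.

[MM] M.-P. Malliavin and P. Malliavin, *Integration on loop groups I. Quasi invariant measures*, J. Funct. Anal. 93 (1990).

[MS] P. Malliavin and D. Stroock, *Short time behavior of the heat kernel and its logarithmic derivatives*, J. Differential Geom. 44 (1996).

[PS] A. Pressley and G. Segal, *Loop Groups*, Oxford University Press, 1986.

[S] I. Shigekawa, *De Rham–Hodge–Kodaira's decomposition on an abstract Wiener space*, J. Math. Kyoto Univ. 26 (1986).
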